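\documentclass[11pt,a4paper]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Prob}{Prob}
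\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\BK}{\mathrm{BK}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\f}{\mathrm{f}}
\newfont{\cyr}{wncyr10 scaled 1100}
\newcommand{\Sha}{\mbox{\cyr{X}}}

\subjclass{11F80, 11F33, 11R45}
\keywords{Modular forms, Selmer groups, localization at $p$, level raising}

\begin{document}

\title[Selmer groups of congruent modular forms]{Selmer groups of congruent modular forms and their localization at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We fix a newform of even weight and a prime $p\geq 7$, ordinary or not, and we order by level the newforms which are congruent to it modulo $p$ at admissible levels and are the only such newform of their level. Under explicit hypotheses on the residual representation, we prove that for almost all of them the Bloch--Kato Selmer group has dimension at most one and injects into the local cohomology at $p$. In fact we find the joint distribution of the whole $p^\infty$-Selmer group and of its localization map. The group follows the law of Bhargava, Kane, Lenstra, Poonen and Rains, and the map is a Haar-random character of it. The proof combines level raising with the Chebotarev theorem of Lemke Oliver and Smith.
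\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{K}, Kolyvagin showed that his derived Heegner classes determine the Selmer group of an elliptic curve as soon as one of them is non-zero. This non-vanishing is now known in many cases. We mention \cite{Z,BCGS,LZ} in weight $2$, the work of Longo, Pati and Vigni \cite{LPV} for ordinary forms of higher weight, and that of Da Ronche \cite{DR} at non-ordinary primes. Two questions are left open by these theorems. The first is which Selmer groups actually occur, and how often the rank exceeds one. The second is whether a non-zero Selmer group is visible locally at $p$. A rational point of infinite order on an elliptic curve has non-zero $p$-adic logarithm, but no such statement is known for a Heegner cycle of higher weight, even if its Abel--Jacobi image is non-zero. We are going to answer both questions for almost all the members of a family of forms with fixed residual representation.

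\subsection{Setting}\label{sec:setting}

Let $k\geq 2$ be even, let $f\in S_k(\Gamma_0(N))$ be a newform and let $p\nmid N$ be a prime. We fix an embedding $\overline{\Q}\hookrightarrow\overline{\Q}_p$. For a newform $g$ of weight $k$ and trivial character, $\rho_g$ is the self-dual twist of its $p$-adic Galois representation, whose determinant is the cyclotomic character $\chi_p$. Let
$$\rb:G_\Q\rightarrow\GL_2(\F)$$
be the reduction of $\rho_f$, realized over the field $\F$ generated by its traces. We write $q=|\F|$, $\OO$ for the ring of Witt vectors of $\F$, and $E=\OO[1/p]$.

A prime $\ell\nmid Np$ is \textbf{admissible} if $p\nmid\ell^2-1$ and $\rb(\Frob_\ell)$ has eigenvalues $\epsilon_\ell\ell$ and $\epsilon_\ell$ for a sign $\epsilon_\ell=\pm1$, which is then unique. A \textbf{level} is a square-free product $m$ of admissible primes. We call $m$ \textbf{isolated} if exactly one newform $g\in S_k(\Gamma_0(Nm))$ has residual representation $\rb$. In this case we write $g=g_m$ and we call $g$ an isolated newform. Its representation is defined on an $\OO$-lattice $T_g$, and we set $V_g=T_g[1/p]$ and $A_g=V_g/T_g$.

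The \textbf{density} of a set of levels $\mathcal{A}$ in a larger one $\mathcal{B}$ is the logarithmic density
$$\lim_{X\to\infty}\ \sum_{m\in\mathcal{A},\,m\leq X}\frac1m\ \Big/\sum_{m\in\mathcal{B},\,m\leq X}\frac1m .$$
The density of a set of isolated newforms is the density of their levels among the isolated levels, and ``almost all'' means density one.

\subsection{Main result}

The second question above is the following folklore statement. For elliptic curves it follows from the finiteness of the $p$-part of the Shafarevich--Tate group.

\begin{conjecture}\label{conj}
If $H^1_\f(\Q,V_g)\neq0$ then $\loc_p:H^1_\f(\Q,V_g)\rightarrow H^1_\f(\Q_p,V_g)$ is not zero.
\end{conjecture}

The following hypotheses are in force throughout the paper.

\begin{assumption}\label{Ass}~
\begin{itemize}
\item $p\geq7$ and $p>k+1$;
\item $\rb(G_\Q)$ contains $\SL_2(\F)$;
\item $N$ is square-free and $\rb$ is ramified at every prime dividing $N$;
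\item $H^0(\Q_p,\rb)=0$.
\end{itemize}
\end{assumption}

The last condition follows from the first if $k>2$ or if $f$ is non-ordinary at $p$. For example, Ramanujan's $\Delta$ satisfies the assumption for all $p\geq17$ other than $23$ and $691$. Our first result says that most levels are isolated. We set $\pi_0:=\prod_{i\geq1}(1-q^{-i})$.

\begin{theorem}\label{thmA}
The isolated levels have density $\pi_0$ among all levels. The isolated newforms $g$ for which $\Sel_\BK(\Q,A_g)$ has even corank have density $1/2$.
\end{theorem}

By a \textbf{pair} we mean a cofinitely generated $\OO$-module $S$ with a homomorphism $\lambda:S\rightarrow E/\OO$, up to isomorphism. Since $H^1_\f(\Q_p,A_g)\cong E/\OO$, an isolated newform gives a pair
$$\mathbf{S}(g):=\big(\Sel_\BK(\Q,A_g),\loc_p\big).$$
The kernel of $\loc_p$ is the strict Selmer group. For $e\in\{0,1\}$ we define a probability distribution $\PP_e$ on pairs as follows. Choose an integer $c\geq0$ with $c\equiv e\bmod2$ with probability
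\begin{equation}\label{PR}
\prod_{j\geq1}(1+q^{-j})^{-1}\prod_{j=1}^c\frac{q}{q^j-1}.
\end{equation}
Then choose a Haar-random alternating matrix $Y\in \mathrm{M}_c(\OO)$, let $S$ be the kernel of $pY$ on $(E/\OO)^c$, and choose a Haar-random $\lambda\in\Hom_\OO(S,E/\OO)$. Our main result is the following.

\begin{theorem}\label{thmB}
For every set $\mathcal{S}$ of pairs, the isolated newforms $g$ with $\mathbf{S}(g)\in\mathcal{S}$ have density
$$\tfrac12\PP_0(\mathcal{S})+\tfrac12\PP_1(\mathcal{S}).$$
\end{theorem}

We write $\Sha(g)$ for the quotient of $\Sel_\BK(\Q,A_g)$ by its maximal divisible submodule.

\begin{corollary}\label{cor}~
\begin{enumerate}
\item For almost all isolated newforms $g$ the map $\loc_p$ is injective on $H^1_\f(\Q,V_g)$. In particular Conjecture \ref{conj} holds for them. Each of the dimensions $0$ and $1$ occurs with density $1/2$.
\item For almost all $g=g_m$ we have $H^2(\Z[1/Npm],V_g)=0$. The strict Selmer group of $A_g$ vanishes with density $\prod_{j\geq1}(1+q^{-j})^{-1}$.
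\item Among the forms of corank one, a generator of $H^1_\f(\Q,T_g)$ is exactly divisible by $p^j$ in $H^1(\Q_p,T_g)$ with density $(1-q^{-1})q^{-j}$, independently of $\Sha(g)$.
\item Let $\F=\F_p$ and let $H$ be a finite abelian $p$-group with a perfect alternating pairing. Among the forms of corank $e\in\{0,1\}$, those with $\Sha(g)\cong H$ have density
$$\frac{|H|^{1-e}}{|\Sp(H)|}\prod_{i>e}(1-p^{1-2i}).$$
\end{enumerate}
\end{corollary}

These results are statistical. We do not prove Conjecture \ref{conj} for any given form, we say nothing about the levels that are not isolated, and we do not obtain natural densities.

The law of $S$ is the one conjectured for elliptic curves by Poonen and Rains \cite{PR} and by Bhargava, Kane, Lenstra, Poonen and Rains \cite{BKLPR}, and (4) is the prediction of Delaunay. Over number fields, the closest result is the theorem of Smith \cite{Sm} on $p^\infty$-Selmer groups of twists of degree $p$, which gives this law for $p=2$. For Selmer groups modulo $p$ in twist families see also \cite{Ka,KMR,KP,BFM}. Quadratic twists are congruent modulo $2$, and our family is a substitute for them when $p$ is odd. Le Hung and Li \cite{LL} used level raising to prescribe $2$-Selmer ranks. Equidistribution of the localizations of $5$-Selmer elements of elliptic curves was used by Bhargava and Skinner in \cite{BS}.

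\subsection{Strategy of proof}

The forms $g_m$ are congruent only modulo $p$, while the $p^n$-Selmer group depends on $\rho_{g_m}$ modulo $p^n$, which changes with $m$. We show that one can nevertheless move inside the family without changing this representation.
\begin{enumerate}
\item For almost all levels $m$, all the number fields of bounded degree that are unramified outside $Npm$ satisfy the Chebotarev theorem for primes much smaller than $m$ (Lemma \ref{cheb}). We deduce this from \cite{LOS}.
\item We fix a representation modulo $p^n$ and we add many small primes that are admissible modulo $p^n$. The pair is then computed by a random alternating matrix. A second matrix decides whether the new level is isolated.
\item The Chebotarev theorem does not control the diagonal of the second matrix, whose entries resemble the spins of \cite{FIMR}. We prove that the other entries are independent of the diagonal, and that this is enough (Proposition \ref{mix}).
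\item By a double counting, a typical $\rho_{g_m}$ is unramified modulo $p^n$ at many small prime factors of $m$ (Lemma \ref{rem}). We remove some of them and choose them again using the previous steps.
\end{enumerate}
Lowering Selmer ranks with admissible primes goes back to Ramakrishna \cite{Ra} and Khare--Ramakrishna \cite{KR} for the adjoint representation, and to Bertolini--Darmon \cite{BD}, Howard \cite{H} and Zhang \cite{Z} for $\rb$. Viewing the rank as a random walk is the idea of Swinnerton-Dyer developed in \cite{KMR}. Presentations of Selmer groups by skew matrices appear in \cite{MR}.

\subsection{Structure of the paper}

In \autoref{sec:2} we define Selmer groups and relate them to isolated newforms. In \autoref{sec:3} we describe their behaviour under level raising. The analytic tools are collected in \autoref{sec:4}, and two facts on random matrices in \autoref{sec:5}. In \autoref{sec:6} we treat a fixed representation modulo $p^n$. The theorems are proved in \autoref{sec:7} and the corollary in \autoref{sec:8}.

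\subsection{Notation}
\begin{itemize}
\item The integer $n\geq1$ is fixed until the end of \autoref{sec:7}, and $R:=\OO/p^n$.
\item $\Vb$ is the space of $\rb$, $W:=\ad^0\rb$, and $W^*:=W(1)$ is its Cartier dual.
\item For a lift $\rho:G_\Q\rightarrow\GL_2(R)$ of $\rb$ with determinant $\chi_p$, we denote by $M$ its underlying module. The determinant identifies $M$ with its Cartier dual, and the resulting $R$-valued local Tate pairings $\langle\cdot,\cdot\rangle_v$ are symmetric.
\item $\omega(m)$ is the number of prime factors of $m$, and $\EE$ denotes expectation.
\end{itemize}

\section{Selmer groups}\label{sec:2}

\subsection{Deformations}

\begin{definition}
Let $m$ be a level. A deformation of $\rb$ has \textbf{type} $m$ if
\begin{itemize}
\item its determinant is $\chi_p$ and it is unramified outside $Npm$;
\item at $p$ it is Fontaine--Laffaille, with the weights of $\rho_f$;
\item it is minimally ramified at the primes dividing $N$;
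\item at every $\ell\mid m$ it is conjugate to $\tau_\ell\otimes\left(\begin{smallmatrix}\chi_p&*\\0&1\end{smallmatrix}\right)$, where $\tau_\ell$ is the unramified character with $\tau_\ell(\Frob_\ell)=\epsilon_\ell$.
\end{itemize}
\end{definition}

These local conditions are formally smooth. Their tangent spaces in $H^1(\Q_v,W)$ have dimension $h^0(\Q_v,W)$ for finite $v\neq p$, and $h^0(\Q_p,W)+1$ at $p$ (see \cite{Ra} and \cite[\S2.4]{CHT}). They define a Selmer group $\Sel_m(W)$, and their annihilators define $\Sel_m(W^*)$. Since $\rb$ is odd, the Greenberg--Wiles formula gives
$$a(m):=\dim_\F\Sel_m(W)=\dim_\F\Sel_m(W^*).$$

\begin{proposition}\label{RT}
A level $m$ is isolated if and only if $a(m)=0$. In this case $\rho_{g_m}$ is defined over $\OO$, and its reduction is the only deformation of type $m$ to $R$.
\end{proposition}

\begin{proof}
Let $\mathcal{D}_m$ be the universal deformation ring of type $m$, and let $\mathcal{D}'_m$ be the ring obtained by imposing no condition at the primes dividing $m$. By the modularity lifting theorem of \cite[\S3]{DFG}, $\mathcal{D}'_m$ is a reduced Hecke algebra, finite and flat over $\OO$, whose $\overline{\Q}_p$-points come from newforms of weight $k$ and trivial character. Hence its quotient $\mathcal{D}_m$ is finite over $\OO$, and $\mathcal{D}_m[1/p]$ is reduced.

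As the local conditions are smooth, $\mathcal{D}_m$ has a presentation over $\OO$ with $\dim\Sel_m(W)$ generators and at most $\dim\Sel_m(W^*)$ relations \cite{Bo}. So it is a complete intersection, flat over $\OO$, and its rank is the number of its $\overline{\Q}_p$-points. Such a point is ramified at every $\ell\mid m$ by the Ramanujan bound. By local-global compatibility, these points are exactly the newforms of level $Nm$ lifting $\rb$. Thus $m$ is isolated if and only if $\mathcal{D}_m=\OO$, which means $a(m)=0$.
\end{proof}

\subsection{Selmer groups modulo $p^n$}

Let $\rho$ be a deformation of type $m$ to $R$. For $\ell\mid m$ let $M^+\subset M$ be the line on which $G_{\Q_\ell}$ acts by $\tau_\ell\chi_p$, and let $M^-=M/M^+$. We define $\Sel_m(M)\subset H^1(\Q,M)$ by the local conditions
$$\begin{cases}
H^1_\unr(\Q_v,M)&\text{if }v\nmid pm,\\
H^1_\ord(\Q_v,M):=\ker\big(H^1(\Q_v,M)\rightarrow H^1(\Q_v,M^-)\big)&\text{if }v\mid m,\\
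H^1_\f(\Q_p,M)&\text{if }v=p.
\end{cases}$$
The last group consists of the Fontaine--Laffaille extensions. For any Fontaine--Laffaille lattice $T$ lifting $M|_{G_{\Q_p}}$ it is the image of $H^1_\f(\Q_p,T)$, by \cite[Lemmas 4.4 and 4.5]{BK}. Since $H^0(\Q_p,\Vb)=0$, the module $H^1(\Q_p,M)$ is free of rank two over $R$, and $H^1_\f(\Q_p,M)$ is a direct summand of rank one.

Each condition is its own annihilator. At $p$ this follows from \cite[Proposition 3.8]{BK}, and at $v\mid m$ from the duality between $M^+$ and $M^-$. Taking $n=1$ we set
$$s(m):=\dim_\F\Sel_m(\Vb).$$

\begin{lemma}\label{control}~
\begin{enumerate}
\item If $s(m)=0$ then $\Sel_m(M)=0$.
\item If $m$ is isolated then $\Sel_m(M)=\Sel_\BK(\Q,A_{g_m})[p^n]$, compatibly with $\loc_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $H^1(\Q,M)[p]=H^1(\Q,\Vb)$ because $\Vb$ has no invariants. So it suffices to see that the local conditions for $M$ pull back to those for $\Vb=M[p]$. For $v\nmid pm$, the map $M\rightarrow M/M[p]$ is surjective on inertia invariants, so $H^1(I_v,\Vb)\rightarrow H^1(I_v,M)$ is injective. For $v\mid m$, the map $H^1(\Q_v,M^-[p])\rightarrow H^1(\Q_v,M^-)$ is injective. At $p$ we have $H^1_\f(\Q_p,\Vb)=H^1_\f(\Q_p,M)[p]$.

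(2) Put $g=g_m$ and $A=A_g$. By Proposition \ref{RT} we have $M=A[p^n]$, and $H^1(\Q,M)=H^1(\Q,A)[p^n]$. The conditions at $p$ agree by the description above. Let $v\neq p$. Then $V_g$ has no cohomology over $\Q_v$, so $H^1(\Q_v,A)$ is finite and $H^1_\f(\Q_v,A)=0$. The kernel of $H^1(\Q_v,M)\rightarrow H^1(\Q_v,A)$ has order $|H^0(\Q_v,M)|$, and so does our self-dual local condition. The image of that condition lies in the image of $A^{I_v}/(\Frob_v-1)$ if $v\nmid m$, and of $H^1(\Q_v,A^+)$ if $v\mid m$. Both groups are divisible, so the image is zero and the condition equals the kernel.
\end{proof}

\section{Level raising}\label{sec:3}

\subsection{Adding one prime}

\begin{definition}
Let $\rho$ be a deformation of type $m$ to $R$. An admissible prime $\ell\nmid m$ is \textbf{$\rho$-admissible} if $\rho(\Frob_\ell)$ is conjugate to $\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$.
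\end{definition}

In this case $\epsilon_\ell=1$ and $\rho$ also has type $m\ell$. Conversely, if $\rho$ has type $m\ell$, is unramified at $\ell$ and $\epsilon_\ell=1$, then $\rho$ has type $m$ and $\ell$ is $\rho$-admissible.

For an admissible prime $\ell$ we have $W\cong\F(-1)\oplus\F\oplus\F(1)$ over $\Q_\ell$. For a $\rho$-admissible prime we have $M\cong R\oplus R(1)$. Since $\ell^2\not\equiv1\bmod p$, only the twists by $0$ and $1$ have cohomology. Thus, for $U=W$, $W^*$ or $M$,
\begin{equation}\label{split}
H^1(\Q_\ell,U)=H^1_\unr(\Q_\ell,U)\oplus H^1_\ord(\Q_\ell,U).
\end{equation}
The summands come from these two twists and are free of rank one. The second summand is the local condition at levels divisible by $\ell$. The unramified summands annihilate each other, and so do the ordinary ones.

\begin{lemma}\label{step}
Let $\ell\nmid m$ be admissible.
\begin{enumerate}
\item We have $|a(m\ell)-a(m)|\leq1$. If $\loc_\ell$ is non-zero on both $\Sel_m(W)$ and $\Sel_m(W^*)$, then $a(m\ell)=a(m)-1$.
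\item If $\epsilon_\ell=-1$ then $s(m\ell)=s(m)$. If $\epsilon_\ell=1$, then $s(m\ell)=s(m)-1$ when $\loc_\ell$ is non-zero on $\Sel_m(\Vb)$, and $s(m\ell)=s(m)+1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two Selmer groups contain the one which is strict at $\ell$ with codimension at most one. If $\Sel_m(W^*)$ maps onto $H^1_\unr(\Q_\ell,W^*)$, global reciprocity shows that all the classes in $\Sel_{m\ell}(W)$ are unramified at $\ell$. Then $\Sel_{m\ell}(W)$ is the kernel of $\loc_\ell$ on $\Sel_m(W)$.

(2) If $\epsilon_\ell=-1$ then $H^1(\Q_\ell,\Vb)=0$. Otherwise, by Poitou--Tate duality, the Selmer group relaxed at $\ell$ maps onto an isotropic line of $H^1(\Q_\ell,\Vb)$. The only such lines are the two summands in \eqref{split}.
\end{proof}

\subsection{Frobenius elements}

Let $G=\rho(G_\Q)$. Since $p\geq5$, no proper subgroup of $\SL_2(R)$ maps onto $\SL_2(\F)$ by \cite[Theorem 2.1]{Ri}. Applying this to the commutator subgroup of $G$, we see that $G$ consists of all the matrices with determinant in $(\Z/p^n)^\times$.

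A \textbf{marked prime} $\fl=(\ell,\sigma)$ is an admissible prime together with a Frobenius element $\sigma\in G_\Q$ above it. For each $\gamma\in G$ and $U\in\{M,\Vb,W,W^*\}$ such that $U/(\gamma-1)U$ is free of rank one, we fix a basis of this module. If a class $x\in H^1(\Q,U)$ is unramified at $\ell$, we write $x(\fl)$ for the coordinate of $x(\sigma)$ in $U/(\sigma-1)U\cong H^1_\unr(\Q_\ell,U)$. For $U=M$ or $\Vb$ we use this notation only when $\ell$ is $\rho$-admissible.

Let $M'$ be $M$ or $\Vb$. We call classes $x_i\in H^1(\Q,U_i)$, with $U_i\in\{M',W,W^*\}$, \textbf{independent} if those with the same coefficients have $\F$-linearly independent reductions modulo $p$.

\begin{lemma}\label{kummer}
Let $L$ be the field cut out by $\rho$. If the classes $x_i$ are independent, then their restrictions define a surjection $G_L\rightarrow\bigoplus_iU_i$.
\end{lemma}

\begin{proof}
We first show that $H^1(G,U)=0$ for $U=\Vb,W,W^*$. For $\Vb$ this holds because $-1\in G$. For the other two it is enough to prove that $H^1(\SL_2(R),W)=0$. We have $H^1(\SL_2(\F),W)=0$ by \cite[Lemma 2.48]{DDT}. Hence a non-trivial cocycle is non-zero on the kernel of reduction, and maps it onto $W$. The set where the cocycle vanishes is then a proper subgroup mapping onto $\SL_2(\F)$, which is impossible.

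So the reductions of the $x_i$ remain linearly independent on $G_L$. The image of $G_L$ is a $\Z_p[G]$-submodule of $\bigoplus U_i$, and by Nakayama's lemma we may work modulo $p$. Now $\Vb$, $W$ and $W^*$ are absolutely irreducible over $\F$ already on $\SL_2(\F)$, with trace field $\F$. Thus they are simple $\F_p[G]$-modules with endomorphism ring $\F$, and they are pairwise non-isomorphic. If the image were a proper submodule, we would get a linear relation among classes with the same coefficients.
\end{proof}

\subsection{Adding several primes}\label{sec:mat}

Let $u$ be a level, and let $U$ be $W$ or $M$. In the second case we assume that $\rho$ has type $u$ and that the primes below are $\rho$-admissible. Suppose that $\Sel_u(U)=0$, so that also $\Sel_u(U^*)=0$.

For a marked prime $\fl$ with $\ell\nmid u$, let $b_\fl$ and $b^*_\fl$ be the unramified local classes of $U$ and $U^*$ with coordinate $1$. Let $c_\fl$ and $c^*_\fl$ be the ordinary classes with $\langle c_\fl,b_\fl^*\rangle=\langle b_\fl,c^*_\fl\rangle=1$.

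By Poitou--Tate duality, the Selmer group relaxed at a finite set of primes maps isomorphically onto the sum of the quotients of the local groups by the local conditions. In particular there is a unique class $h_\fl\in H^1(\Q,U)$ which satisfies the conditions of level $u$ away from $\ell$ and has $\loc_\ell h_\fl\equiv c_\fl$ modulo $b_\fl$. We define $h^*_\fl\in H^1(\Q,U^*)$ in the same way. For $\ell'\neq\ell$ we write
$$\loc_\ell h_\fl=c_\fl+A^U_{\fl\fl}b_\fl,\qquad\loc_{\ell'}h_\fl=A^U_{\fl'\fl}b_{\fl'}.$$
Global reciprocity for $h_{\fl'}$ and $h_\fl^*$ gives the second of the formulas
\begin{equation}\label{entries}
A^U_{\fl'\fl}=h_\fl(\fl'),\qquad A^U_{\fl\fl'}=-h^*_\fl(\fl').
\end{equation}

For $U=M$ we also allow the index $p$. We choose a generator $b_p$ of $H^1_\f(\Q_p,M)$ and an isotropic $c_p$ with $\langle b_p,c_p\rangle=1$, and we define $h_p$ and the entries involving $p$ in the same way. Here $h^*_v=h_v$. Reciprocity for $h_v$ and $h_w$, including $v=w$, shows that $A^M$ is alternating.

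\begin{lemma}\label{matrix}
Let $\fl_1,\dots,\fl_r$ be marked primes as above, with distinct $\ell_i$, and let $m=u\ell_1\cdots\ell_r$. The classes $h_{\fl_i}$, together with $h_p$ when $U=M$, are independent, and so are the $h^*_{\fl_i}$. Moreover
$$\Sel_m(U)\cong\ker\big(A^U_{\fl_i\fl_j}\big)_{1\leq i,j\leq r}.$$
For $U=M$, the map $\loc_p$ corresponds to $(x_j)\mapsto\sum_jA^M_{p\fl_j}x_j$.
\end{lemma}

\begin{proof}
Independence is seen on the components along the classes $c_v$ and $c^*_v$. The $h_{\fl_j}$ form a basis of the Selmer group relaxed at $\ell_1,\dots,\ell_r$. A class $\sum x_jh_{\fl_j}$ is ordinary at $\ell_i$ exactly when its component $\sum_jA^U_{\fl_i\fl_j}x_j$ along $b_{\fl_i}$ vanishes.
\end{proof}

\section{Typical levels}\label{sec:4}

\subsection{A product measure}

From now on $o(1)$ refers to $X\to\infty$, with all the other parameters fixed. The admissible primes have a density $\delta$ with $0<\delta<1$. Half of them have sign $1$, because $-1\in\rb(G_\Q)$. We set
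$$J=\lceil\log_2X\rceil,\qquad j_0=\lceil(\log J)^2\rceil,\qquad I_j=(2^j,2^{j+1}].$$
Let $\mu$ be the probability measure on the levels with no prime factor above $2^J$ for which $\mu(m)$ is proportional to $1/m$. Under $\mu$ the events $\ell\mid m$ are independent, with probability $1/(\ell+1)$.

Let $\mathcal{P}$ be the set of admissible primes in the intervals $I_j$ with $j_0\leq j<\sqrt J$, and let
$$\Lambda:=\sum_{\ell\in\mathcal{P}}\frac1\ell\asymp\log J.$$
We denote by $m^\sharp$ the product of the prime factors of $m$ outside $\mathcal{P}$. A \textbf{random prime} of a finite set is chosen with probability proportional to $1/\ell$. We mark it by a Haar-random conjugate of a Frobenius element.

\begin{lemma}\label{cut}
We have $\mu(m\leq X)\geq1-\delta+o(1)$ and $\mu(m^\sharp\leq X<m)=o(1)$.
\end{lemma}

\begin{proof}
The mean of $\log m$ is $(\delta+o(1))\log X$, so the first claim is Markov's inequality. The mean of $\log(m/m^\sharp)$ is $O(\sqrt J)$, so $m/m^\sharp\leq2^{J^{3/4}}$ with probability $1-o(1)$. A multiplicative function $0\leq\phi\leq1$ satisfies
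$$\sum_{m\leq x}\phi(m)\ll\frac{x}{\log x}\sum_{m\leq x}\frac{\phi(m)}{m}$$
by \cite[Chapter III.3]{T}. Hence $\mu(x<m\leq2x)\ll1/\log x$, and $\mu(X<m\leq2^{J^{3/4}}X)\ll J^{-1/4}$.
\end{proof}

So densities may be computed with $\mu$ conditioned on $m^\sharp\leq X$. This event is not affected by the primes of $\mathcal{P}$.

\subsection{The Chebotarev theorem}

We use the following result of Lemke Oliver and Smith. Here $\Delta_K$ is the absolute value of the discriminant of $K$.

\begin{theorem}\label{LOS}
Let $d\geq2$ and $0<\varepsilon<1$. Call a non-trivial Galois extension $K/\Q$ of degree at most $d$ exceptional if some faithful irreducible character $\psi$ of $\Gal(K/\Q)$ satisfies
$$\Big|\sum_{\ell\leq H}\psi(\Frob_\ell)\Big|\geq\frac{H}{\log H}\exp\big(-c\sqrt{\log H}\big)\quad\text{for some }H\geq(\log\Delta_K)^{2+d/(2\varepsilon)},$$
where the sum is over unramified primes and $c=\min\{\sqrt\varepsilon/18,\,1/(29\sqrt d)\}$. The number of exceptional fields with $\Delta_K\leq Y$ is $O_{d,\varepsilon}(Y^{2\varepsilon})$.
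\end{theorem}

\begin{proof}
This is contained in \cite[Definition 1.8 and Theorem 1.9]{LOS}.
\end{proof}

\begin{lemma}\label{cheb}
Fix $d\geq2$. There is a set of levels, called \textbf{$d$-good}, which is closed under taking divisors, has measure $1-o(1)$ and has the following property. Let $m$ be $d$-good, let $\Omega/\Q$ be Galois of degree at most $d$ and unramified outside $Npm$, and let $C$ be a conjugacy class of $\Gal(\Omega/\Q)$. Then
$$\#\{\ell\leq H:\ell\nmid Npm,\ \Frob_\ell\in C\}=\Big(\frac{|C|}{[\Omega:\Q]}+o(1)\Big)\frac{H}{\log H},$$
uniformly in $m$, $\Omega$ and $H\geq2^{j_0}$.
\end{lemma}

\begin{proof}
Take $\varepsilon=1/(4d)$. Choose $D(X)\to\infty$ so slowly that the usual Chebotarev theorem holds uniformly for $H\geq2^{j_0}$ in the finitely many fields with $\Delta_K\leq D(X)$. We call $m$ good if $\omega(m)\leq J$ and no exceptional field with $\Delta_K>D(X)$ is unramified outside $Npm$.

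If $K$ has degree at most $d$, the product of its ramified primes not dividing $Np$ is $\gg\Delta_K^{1/d}$. So $K$ is unramified outside $Npm$ with probability $O(\Delta_K^{-1/d})$. The sum of $\Delta_K^{-1/d}$ over the exceptional fields converges by Theorem \ref{LOS}. Thus the good levels have measure $1-o(1)$.

Let $m$ be good. A non-trivial irreducible character of $\Gal(\Omega/\Q)$ is a faithful character of $\Gal(K/\Q)$ for some $K\subset\Omega$. We have $\log\Delta_K\ll J^2$, and $2^{j_0}$ grows faster than any power of $J$. Either $K$ is not exceptional, or $\Delta_K\leq D(X)$. In both cases the character sum is $o(H/\log H)$. The $O(J)$ primes dividing $Npm$ are negligible, and we conclude by orthogonality.
\end{proof}

\begin{lemma}\label{equi}
Fix $r$, and let $d$ be large in terms of $n$ and $r$. Let $m$ be $d$-good, let $\rho$ have type $m$, and let $x_1,\dots,x_r$ be independent classes unramified outside $Npm$. Let $\fl$ be a random $\rho$-admissible prime of $\mathcal{P}$, or of an interval $I_j$ with $j\geq j_0$. Then $(x_1(\fl),\dots,x_r(\fl))$ is uniformly distributed, up to an error $o(1)$ which is uniform in all the data.

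If the classes have coefficients in $W$ or $W^*$, the same holds for a random admissible prime not dividing $m$. Finally, the sum of $1/\ell$ over the $\rho$-admissible primes of $\mathcal{P}$ is at least $c_n\Lambda$, with $c_n>0$ independent of $m$ and $\rho$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the extension of $L$ cut out by the $x_i$. It is Galois over $\Q$, of bounded degree and unramified outside $Npm$. By Lemma \ref{cheb} and partial summation, the marked Frobenius elements are equidistributed in $\Gal(\Omega/\Q)$. Being admissible, or $\rho$-admissible, is a non-empty condition on their image in $G$. Fix $\sigma$ satisfying this condition. For $\tau\in\Gal(\Omega/L)$ we have $x_i(\tau\sigma)=x_i(\tau)+x_i(\sigma)$. By Lemma \ref{kummer}, these values are uniformly distributed in $\bigoplus U_i$ as $\tau$ varies.
\end{proof}

\subsection{Ranks modulo $p$}

\begin{lemma}\label{tail}
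Let $\alpha$ be one of the functions $a$ and $s$. For every $\theta\geq4$ there is $C_\theta$ such that, for all $r\geq0$,
$$\limsup_{X\to\infty}\mu\big(\alpha(m)\geq r\big)\leq C_\theta\theta^{-r}.$$
\end{lemma}

\begin{proof}
Choose $r_0$ with $2\theta q^{-r_0}<1/8$, and take $d$ large in terms of $r_0$. Let $m$ be $d$-good with $\alpha(m)\geq r_0$, and let $\ell\nmid m$ be a random admissible prime of $I_j$, with $j\geq j_0$. We apply Lemma \ref{equi}, with $n=1$, to $r_0$ independent classes in each Selmer group. By Lemma \ref{step}, the rank $a$ drops with probability at least $1-2q^{-r_0}-o(1)$. The same is true for $s$ among the primes of sign $1$, while the other primes leave $s$ unchanged. In both cases, for large $X$,
\begin{equation}\label{drift}
\EE\,\theta^{\alpha(m\ell)-\alpha(m)}\leq3/4.
\end{equation}

Now let $m$ be distributed according to $\mu$, and let $m(j)$ be the product of its prime factors up to $2^j$. Let $\mathcal{E}_j$ be the event that $m(j)$ is $d$-good and has at most one prime factor in each $I_i$ with $j_0\leq i<j$. The sum $\nu_j$ of $1/\ell$ over the admissible primes of $I_j$ satisfies $\nu_j\asymp1/j$. So $\sum_{j\geq j_0}\nu_j^2=o(1)$ and $\mu(\mathcal{E}_J)=1-o(1)$.

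Set $F_j=\EE\big(\theta^{\alpha(m(j))}1_{\mathcal{E}_j}\big)$. Given $m(j)$, we have $m(j+1)=m(j)$ with probability at most $1/(1+\nu_j)$, and $m(j+1)=m(j)\ell$ with probability at most $\ell^{-1}/(1+\nu_j)$. Using \eqref{drift} when $\alpha(m(j))\geq r_0$, we obtain
$$F_{j+1}\leq\frac{1+3\nu_j/4}{1+\nu_j}F_j+\theta^{r_0}\nu_j\leq(1-\nu_j/8)F_j+\theta^{r_0}\nu_j.$$
Therefore
$$F_J\leq8\theta^{r_0}+F_{j_0}\exp\Big(-\frac18\sum_{j_0\leq j<J}\nu_j\Big).$$
Since $\alpha(m)\leq\alpha(1)+\omega(m)$, we have $F_{j_0}\ll\prod_{\ell\leq2^{j_0}}(1+\theta/\ell)\ll j_0^\theta$. This is a power of $\log J$, while the exponential is bounded by a negative power of $J$. So $F_J\leq8\theta^{r_0}+o(1)$, and Markov's inequality gives the lemma.
\end{proof}

\section{Random matrices}\label{sec:5}

We denote by $\PP^{(n)}_e$ the distribution of $(S[p^n],\lambda|_{S[p^n]})$ under $\PP_e$. We identify $(E/\OO)[p^n]$ with $R$, and we read the index $e$ modulo $2$.

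\begin{lemma}\label{alt}
Let $A\in\mathrm{M}_r(R)$ be a uniform alternating matrix and let $b\in R^r$ be uniform and independent of $A$. As $r\to\infty$ with $r\equiv e\bmod2$, the distribution of $(\ker A,\ x\mapsto b\cdot x)$ converges to $\PP_e^{(n)}$ in total variation.
\end{lemma}

\begin{proof}
We lift $A$ and $b$ to Haar-random elements over $\OO$. The corank $c$ of $A$ modulo $p$ has the limiting distribution \eqref{PR}, by the classical count of alternating matrices of given rank (see \cite{FG}). Fix $A$ modulo $p$. After a change of basis we can split off an invertible block of size $r-c$. The remaining block is $pY$, with $Y$ Haar-random and alternating. If $S$ is the kernel of $A$ on $(E/\OO)^r$, the map $\OO^r\rightarrow\Hom_\OO(S,E/\OO)$ is surjective. So $b$ induces a Haar-random $\lambda$.
\end{proof}

\begin{lemma}\label{diag}
Let $B\in\mathrm{M}_r(\F)$ have a prescribed diagonal and independent uniform entries elsewhere. Then $\Prob(\det B\neq0)\to\pi_0$ as $r\to\infty$, uniformly in the diagonal.
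\end{lemma}

\begin{proof}
Let $Z\subset\F^r$ have dimension $t$. The $i$-th row of $B$ kills $Z$ with probability $q^{-t}$ if $Z$ does not contain the $i$-th basis vector, and with probability at most $q^{1-t}$ otherwise. The space $Z$ contains at most $t$ basis vectors. For fixed $t$, the proportion of the spaces $Z$ containing one of them tends to $0$.

Hence the number $N_t$ of $t$-dimensional subspaces of $\ker B$ satisfies
$$\EE N_t\rightarrow|\GL_t(\F)|^{-1},\qquad\EE N_t\leq q^t|\GL_t(\F)|^{-1}.$$
By the $q$-binomial theorem, $\sum_t(-1)^tq^{t(t-1)/2}N_t$ equals $1$ if $\ker B=0$ and $0$ otherwise. Dominated convergence and an identity of Euler give
$$\Prob(\det B\neq0)\rightarrow\sum_{t\geq0}\frac{(-1)^t}{(q-1)\cdots(q^t-1)}=\pi_0.\qedhere$$
\end{proof}

\section{Proof of the main result: fixed representation modulo $p^n$}\label{sec:6}

\begin{proposition}\label{mix}
There are numbers $\varepsilon_\kappa\to0$ such that, for every integer $\kappa\geq2$, the following holds for all $u$ in a set of levels $\mathcal{U}_\kappa$ of measure $1-o(1)$. Suppose that $a(u),s(u)\leq\kappa/10$ and let $\rho$ be any deformation of type $u$ to $R$. Choose independent random $\rho$-admissible primes $\ell_1,\dots,\ell_{3\kappa}$ of $\mathcal{P}$, and set $m=u\ell_1\cdots\ell_{3\kappa}$. Then, for every set $\mathcal{S}$ of pairs,
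$$\Big|\Prob\big(m\text{ is isolated and }(\Sel_m(M),\loc_p)\in\mathcal{S}\big)-\pi_0\,\PP^{(n)}_{s(u)+3\kappa}(\mathcal{S})\Big|\leq\varepsilon_\kappa+o(1),$$
uniformly in $u$, $\rho$ and $\mathcal{S}$.
\end{proposition}

Notice that $s(u)+3\kappa\equiv s(m)\bmod2$ by Lemma \ref{step}. The proof takes up this section. We write $m_i=u\ell_1\cdots\ell_i$, and we call an error \emph{small} if it is bounded by $\varepsilon_\kappa+o(1)$ for some sequence $\varepsilon_\kappa\to0$.

\subsection{Discarding the bad levels}

Choose $d$ so that Lemma \ref{equi} applies to $3\kappa+6$ classes; good will mean $d$-good. Let $u$ be distributed according to $\mu$, and for the moment let the $\ell_i$ be random primes of the whole set $\mathcal{P}$. The product $m$ is square-free with probability $1-o(1)$. Since $\mu(m)=\mu(u)/(\ell_1\cdots\ell_{3\kappa})$, it is square-free but not good with probability at most
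$$\Lambda^{-3\kappa}\sum_{m\text{ not good}}\mu(m)\,\omega(m)^{3\kappa}.$$
This is $o(1)$ by the Cauchy--Schwarz inequality, because $\EE\,\omega(m)^{6\kappa}\ll\Lambda^{6\kappa}$.

Hence there is a set $\mathcal{U}_\kappa$ of good levels, of measure $1-o(1)$, such that for each $u\in\mathcal{U}_\kappa$ the product $m$ is a good level with probability $1-o(1)$, uniformly in $u$. Restricting to $\rho$-admissible primes multiplies the probability of failure by at most $c_n^{-3\kappa}$. So, at a cost of $o(1)$, we may apply Lemma \ref{equi} at every level $m_i$.

\subsection{Reaching trivial Selmer groups}

\begin{lemma}\label{hit}
Outside an event of small probability, there are indices $j\leq\kappa\leq j'\leq2\kappa$ with $s(m_j)=0$ and $a(m_{j'})=0$.
\end{lemma}

\begin{proof}
Let $\alpha$ be $a$ or $s$, and put $\alpha_i=\alpha(m_i)$. By Lemmas \ref{step} and \ref{equi}, we always have $\alpha_{i+1}\leq\alpha_i+1$. Moreover, if $\alpha_i\geq1$, then $\alpha_{i+1}=\alpha_i-1$ with conditional probability at least $1-2/q-o(1)\geq2/3$. So, when $\alpha_i\geq1$, the conditional mean of $2^{\alpha_{i+1}/2}$ is at most $\beta\,2^{\alpha_i/2}$, where $\beta=2\sqrt2/3$.

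Given the first $i$ primes, the probability that $\alpha_i,\dots,\alpha_{i'}$ are all positive is therefore at most $2^{\alpha_i/2}\beta^{i'-i}$. Thus $s$ has no zero in $[0,\kappa]$ with probability at most $(2^{1/20}\beta)^\kappa$, and $2^{1/20}\beta<1$. If $a$ has no zero in $[\kappa,2\kappa]$, then either it has no zero in $[0,2\kappa]$, or its last zero there is at some $i<\kappa$. The probability of this is at most
$$2^{\kappa/20}\beta^{2\kappa}+\sum_{i<\kappa}\sqrt2\,\beta^{2\kappa-i-1}\ll\beta^\kappa.\qedhere$$
\end{proof}

We take for $j$ and $j'$ the least such indices. They are stopping times, so conditioning on the primes up to $j$, or up to $j'$, leaves the later ones independent and identically distributed.

\subsection{The Selmer group and its localization}

We condition on $\fl_1,\dots,\fl_j$. By Lemma \ref{control} we have $\Sel_{m_j}(M)=0$. So \S\ref{sec:mat}, with base level $m_j$, gives classes $h_v$ and an alternating matrix $A=A^M$ indexed by $p,\fl_{j+1},\dots,\fl_{3\kappa}$. If $v$ precedes $\fl_i$ in this list, then $A_{\fl_iv}=h_v(\fl_i)$.

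By Lemmas \ref{matrix} and \ref{equi}, these entries are jointly uniform up to $o(1)$ given the earlier primes. Hence $A$ is a uniform alternating matrix, up to $o(1)$. We have $3\kappa-j\geq2\kappa$ and $j\equiv s(u)\bmod2$. By Lemmas \ref{matrix} and \ref{alt},
\begin{equation}\label{marg}
\Prob\big((\Sel_m(M),\loc_p)\in\mathcal{S}\big)-\PP^{(n)}_{s(u)+3\kappa}(\mathcal{S})\quad\text{is small.}
\end{equation}

\subsection{An independence argument}

Now we condition on $\fl_1,\dots,\fl_{j'}$. With base level $m_{j'}$ and $U=W$, the construction of \S\ref{sec:mat} gives classes, which we call $y_\fl$ and $y^*_\fl$, and a matrix $B=A^W$. It is indexed by the remaining primes, of which there are at least $\kappa$. By Proposition \ref{RT} and Lemma \ref{matrix}, the level $m$ is isolated if and only if $\det B\neq0$.

Some entries of $A$ and $B$ depend on only one of the remaining primes. We collect them in
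$$\mathbf{c}(\fl):=\big(B_{\fl\fl},\,A_{\fl p},\,A_{\fl\fl_{j+1}},\dots,A_{\fl\fl_{j'}}\big).$$
By \eqref{entries}, the entries involving two of them are recorded by
$$[\fl,\fl']:=\big(h_\fl(\fl'),\,y_\fl(\fl'),\,y^*_\fl(\fl')\big)=\big(A_{\fl'\fl},\,B_{\fl'\fl},\,-B_{\fl\fl'}\big)\in R\times\F\times\F.$$

\begin{lemma}\label{indep}
Up to an error $o(1)$ on average over the first $j'$ primes, the symbols $[\fl_i,\fl_{i'}]$ with $j'<i<i'$ are jointly uniform and independent of the family $(\mathbf{c}(\fl_i))_{i>j'}$.
\end{lemma}

\begin{proof}
Let $\psi$ be a non-trivial character of $R\times\F\times\F$. Let $\phi$ and $\phi'$ be arbitrary functions of a marked prime, bounded by $1$. Let $\fl,\fl',\fl''$ be independent random $\rho$-admissible primes of $\mathcal{P}$. The Cauchy--Schwarz inequality in $\fl'$ gives
\begin{equation}\label{CS}
\Big|\EE\,\phi(\fl)\phi'(\fl')\psi([\fl,\fl'])\Big|^2\leq\EE_{\fl,\fl''}\Big|\EE_{\fl'}\,\psi\big([\fl,\fl']-[\fl'',\fl']\big)\Big|.
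\end{equation}
As $j'+2\leq3\kappa$, the product $m_{j'}\ell\ell''$ is a good level with probability $1-o(1)$. In that case the six classes $h_\fl,h_{\fl''},y_\fl,y_{\fl''},y^*_\fl,y^*_{\fl''}$ are independent, and the inner mean is $o(1)$ by Lemma \ref{equi}. So the right-hand side of \eqref{CS} is $o(1)$, and it does not involve $\phi$ or $\phi'$.

By Fourier inversion, it is enough to show that
$$\EE\prod_i\phi_i(\mathbf{c}(\fl_i))\prod_{i<i'}\psi_{ii'}([\fl_i,\fl_{i'}])=o(1)$$
for indicator functions $\phi_i$ and characters $\psi_{ii'}$ which are not all trivial. Choose a non-trivial $\psi_{ii'}$ and fix all the primes except $\fl_i$ and $\fl_{i'}$. Every other factor depends on at most one of these two primes, so \eqref{CS} applies.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{indep}, up to $o(1)$, the entries of $B$ off the diagonal are uniform and independent of both the diagonal of $B$ and the whole matrix $A$. The pair $(\Sel_m(M),\loc_p)$ is a function of $A$. By Lemma \ref{diag}, the probability in Proposition \ref{mix} therefore differs from
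$$\pi_0\Prob\big((\Sel_m(M),\loc_p)\in\mathcal{S}\big)$$
by a small error. We conclude by \eqref{marg}.\qed

\section{Proof of the main result: the whole family}\label{sec:7}

We write $(x)_r=x(x-1)\cdots(x-r+1)$. By \cite{Fl}, the module $\Sha(g)$ carries a perfect alternating pairing, so it is a sum of two isomorphic modules. By Lemma \ref{control}, the corank of $\Sel_\BK(\Q,A_{g_m})$ is then congruent to $s(m)$ modulo $2$.

\subsection{Isolated levels and parity}

\begin{proof}[Proof of Theorem \ref{thmA}]
We take $n=1$, so that the $\rb$-admissible primes are those of sign $1$. Let $\Lambda_+$ be the sum of $1/\ell$ over these primes in $\mathcal{P}$, and let $\omega_+(m)$ be the number of them that divide $m$. Under $\mu$ this is a sum of independent Bernoulli variables, with mean $\Lambda_++O(1)\to\infty$. So $(\omega_+(m))_{3\kappa}/\Lambda_+^{3\kappa}$ tends to $1$ in mean. For any bounded function $\Phi$ it follows that
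$$\sum_m\mu(m)\Phi(m)=\sum_u\mu(u)\,\EE\,\Phi(u\ell_1\cdots\ell_{3\kappa})+o(1),$$
where the $\ell_i$ are as in Proposition \ref{mix}.

For $i\in\{0,1\}$, let $\Phi_i(m)=(-1)^{is(m)}$ if $m$ is isolated and $m^\sharp\leq X$, and let $\Phi_i(m)=0$ otherwise. Proposition \ref{mix} and Lemma \ref{tail} give
$$\sum_m\mu(m)\Phi_i(m)=(-1)^{3\kappa i}\pi_0\sum_{u^\sharp\leq X}\mu(u)(-1)^{is(u)}+O(\varepsilon_\kappa+4^{-\kappa/10})+o(1).$$
For $i=0$ we let $\kappa\to\infty$, and Lemma \ref{cut} gives the first statement. For $i=1$ we add the formulas for $\kappa$ and $\kappa+1$. The main terms cancel, so $\sum\mu(m)\Phi_1(m)\to0$. This is the second statement.
\end{proof}

\subsection{Removable primes}

We return to an arbitrary $n$. For an isolated level $m$, let $\rho_m$ be the reduction of $\rho_{g_m}$ modulo $p^n$.

\begin{definition}
A prime factor $\ell$ of an isolated level $m$ is \textbf{removable} if $\ell\in\mathcal{P}$, $\epsilon_\ell=1$ and $\rho_m$ is unramified at $\ell$. We denote by $\mathcal{R}(m)$ the set of these primes.
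\end{definition}

Let $(\ell_1,\dots,\ell_{3\kappa})$ be a tuple of distinct primes of $\mathcal{R}(m)$, and let $u=m/(\ell_1\cdots\ell_{3\kappa})$. Then $\rho=\rho_m$ has type $u$, and the $\ell_i$ are $\rho$-admissible.

Conversely, let $\rho$ have type $u$, and let the $\ell_i$ be distinct $\rho$-admissible primes of $\mathcal{P}$ such that $m=u\ell_1\cdots\ell_{3\kappa}$ is isolated. Then $\rho$ has type $m$, so $\rho_m=\rho$ by Proposition \ref{RT}. Hence $\mathcal{R}(m)$ consists of the $\ell_i$ and of a set of prime factors of $u$ determined by $\rho$. In particular,
\begin{equation}\label{const}
|\mathcal{R}(m)|\ \text{ and }\ m^\sharp\ \text{ depend only on }\kappa\text{ and }(u,\rho).
\end{equation}

\begin{lemma}\label{rem}
We have
$$\lim_{\eta\to0}\ \limsup_{X\to\infty}\ \mu\big(m\text{ is isolated and }|\mathcal{R}(m)|<\eta\Lambda\big)=0.$$
\end{lemma}

\begin{proof}
Fix $\kappa$ with $\varepsilon_\kappa<\pi_0/4$. Let $\mathcal{E}$ be the set of isolated $u\in\mathcal{U}_\kappa$ with $s(u)\leq\kappa/10$ and $|\mathcal{R}(u)|<\eta\Lambda$. We sum $\mu(u\ell_1\cdots\ell_{3\kappa})$ over $u\in\mathcal{E}$ and over the tuples of $\rho_u$-admissible primes of $\mathcal{P}$ for which the product is isolated. By Proposition \ref{mix} and Lemma \ref{equi}, for large $X$ the sum is at least
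$$\mu(\mathcal{E})\,(c_n\Lambda)^{3\kappa}\,\pi_0/2.$$
On the other hand, each product $m$ has fewer than $\eta\Lambda+3\kappa$ removable primes, and the tuple is taken among them. So the sum is at most $(\eta\Lambda+3\kappa)^{3\kappa}$. Thus
$$\limsup_{X\to\infty}\mu(\mathcal{E})\leq2\pi_0^{-1}(\eta/c_n)^{3\kappa}.$$
By Lemma \ref{tail}, the limit in the statement is then $O(4^{-\kappa/10})$, and $\kappa$ is arbitrarily large.
\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{finite}
Let $\mathcal{S}$ be a set of pairs. For an isolated level $m$, let $1_\mathcal{S}(m)$ be $1$ if the $p^n$-torsion of $\mathbf{S}(g_m)$ lies in $\mathcal{S}$, and $0$ otherwise. Then
$$\sum_{m\text{ isolated},\ m^\sharp\leq X}\mu(m)\Big(1_\mathcal{S}(m)-\PP^{(n)}_{s(m)}(\mathcal{S})\Big)=o(1).$$
\end{proposition}

\begin{proof}
By Lemma \ref{rem}, it is enough to prove the claim for the sum restricted to $|\mathcal{R}(m)|\geq\eta\Lambda$, for each fixed $0<\eta<1$. Fix $\kappa$ with $\varepsilon_\kappa<\pi_0/4$. We share the mass $\mu(m)$ equally among the ordered $3\kappa$-tuples of distinct primes of $\mathcal{R}(m)$. The sum then runs over the data $(u,\rho,\ell_1,\dots,\ell_{3\kappa})$ described above, with weights
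$$\frac{\mu(u)}{(|\mathcal{R}(m)|)_{3\kappa}}\cdot\frac1{\ell_1\cdots\ell_{3\kappa}},$$
whose total is at most $1$. Call $u$ \emph{regular} if $u\in\mathcal{U}_\kappa$ and $a(u),s(u)\leq\kappa/10$.

We first bound the weight of the data with $u$ not regular. The representation $\rho$ is determined by $u$ and the tuple. So this weight is at most
$$\frac{\Lambda^{3\kappa}}{(\eta\Lambda-3\kappa)^{3\kappa}}\,\mu(u\text{ is not regular})\leq2C_\theta\,\eta^{-3\kappa}\theta^{-\kappa/10}+o(1)$$
by Lemma \ref{tail}. We choose $\theta=(2\eta^{-3})^{10}$, which does not depend on $\kappa$. The bound becomes $O_\eta(2^{-\kappa})+o(1)$.

Now fix $(u,\rho)$ with $u$ regular. By \eqref{const}, the first factor of the weight and the conditions $m^\sharp\leq X$ and $|\mathcal{R}(m)|\geq\eta\Lambda$ do not depend on the tuple. So the tuple is distributed as in Proposition \ref{mix}, conditioned on $m$ being isolated. That proposition, applied to the set of all pairs, shows that this event has probability $\pi_0+O(\varepsilon_\kappa)+o(1)$, and at least $\pi_0/2$. Applying it to $\mathcal{S}$ and using Lemma \ref{control}, we find that the conditional mean of $1_\mathcal{S}(m)-\PP^{(n)}_{s(m)}(\mathcal{S})$ is $O(\varepsilon_\kappa)+o(1)$.

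The restricted sum is therefore $O(\varepsilon_\kappa)+O_\eta(2^{-\kappa})+o(1)$. We let $X\to\infty$ and then $\kappa\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{finite}, Theorem \ref{thmA} and Lemma \ref{cut}, the $p^n$-torsion of $\mathbf{S}(g)$ has the distribution $\frac12(\PP_0^{(n)}+\PP_1^{(n)})$ for every $n$.

Call a pair $(S,\lambda)$ \emph{square} if $S/S_{\mathrm{div}}$ is a sum of two isomorphic modules. Call it \emph{generic} if, in addition, $\ker\lambda$ is finite; this forces the corank to be at most one. Every $\mathbf{S}(g)$ is square. There are countably many generic pairs. They have full measure under $\PP_e$, because almost surely $Y$ has corank $e$ and, if $e=1$, the map $\lambda$ is non-zero on $S_{\mathrm{div}}$.

Let $(S,\lambda)$ be generic and write $S=S_{\mathrm{div}}\oplus H$. Choose $t$ such that $p^t$ kills $H$ and $\ker\lambda$, and let $n>2t$. Suppose that a square pair $(S',\lambda')$ has isomorphic $p^n$-torsion, through a map $\varphi$. The module $S'[p^n]$ has at most one cyclic factor of length $n$. Since $S'$ is square, it follows that $S'\cong S$.

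The map $\varphi$ identifies $p^tS[p^n]=S_{\mathrm{div}}[p^{n-t}]$ with $S'_{\mathrm{div}}[p^{n-t}]$. Hence $\varphi(H)$ is a complement of $S'_{\mathrm{div}}$, and the kernels of $\lambda$ and $\lambda'$ on the divisible parts have the same length. So the divisible parts are isomorphic as pairs, and therefore $(S',\lambda')\cong(S,\lambda)$.

Thus each generic pair occurs with the predicted density. These densities add up to $1$, and the theorem follows for every set of pairs.
\end{proof}

\section{Localization at $p$ and Shafarevich--Tate groups}\label{sec:8}

\begin{proof}[Proof of Corollary \ref{cor}]
Under $\PP_e$, almost surely $S$ has corank $e$ and $\ker\lambda$ is finite. The divisible part of $\Sel_\BK(\Q,A_g)$ is $H^1_\f(\Q,T_g)\otimes E/\OO$, so (1) follows.

The local groups $H^2(\Q_v,V_g)$ all vanish, and so do the groups $H^1(\Q_v,V_g)$ for $v\neq p$. By Poitou--Tate duality, $H^2(\Z[1/Npm],V_g)$ is then dual to the kernel of $\loc_p$ on $H^1_\f(\Q,V_g)$. This gives the first claim of (2). For the second, $\ker\lambda=0$ if and only if either $c=0$, or $c=1$ and $\lambda$ is non-zero on $S[p]$. By \eqref{PR}, this has probability $\prod_{j\geq1}(1+q^{-j})^{-1}$ for both parities.

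Given $S$ of corank one, the restriction of $\lambda$ to $S_{\mathrm{div}}\cong E/\OO$ is a Haar-random element of $\OO$. For $\mathbf{S}(g)$, the valuation of this element is the integer $j$ in (3). This proves (3).

Finally, as in the proof of Lemma \ref{alt}, the distribution of $S/S_{\mathrm{div}}$ is the limit of that of the torsion of the cokernel of a large alternating matrix whose size has parity $e$. For $\OO=\Z_p$ this limit is computed in \cite[Theorems 3.9 and 3.11]{BKLPR}, and it is the formula in (4).
\end{proof}

\begin{remark*}
Injectivity of $\loc_p$ on a one-dimensional Selmer group is the local hypothesis under which Skinner \cite{Sk} deduced the non-vanishing of a Heegner point from a main conjecture. Corollary \ref{cor} shows that, in every weight, its analogue over $\Q$ fails only on a set of density zero of our family. It gives no information on Chow groups. In particular, the hypotheses on Abel--Jacobi maps and heights in \cite[\S8]{DR} remain open.
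\end{remark*}

\end{document}
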